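\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\mathbf e}
\newcommand{\DD}{\mathbb D}
\newcommand{\bD}{\mathbf D}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\lessapprox}
\newcommand{\tO}{\widetilde O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\title{Global Nonlinear Stability of Expanding Multi-Solitons of the Planar Faddeev Model and of Wave Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the evolutionary Faddeev model for maps from $\mathbb R^{1+2}$ to $\mathbb S^2$, with the energy critical wave map equation as the case of zero coupling. No symmetry is assumed. For any numbers of solitons and antisolitons, hence in every topological degree, we find an open set of smooth compactly supported data whose solutions are global in the future and converge uniformly to a superposition of that many boosted harmonic maps. The solitons expand at the rate $t\exp(-(1+o(1))\sqrt{\nu\log t})$, where $\nu$ is the least eigenvalue of an explicit matrix determined by their signs and final velocities.\\
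\emph{keywords}: Faddeev model; Wave maps; Multi-solitons; Global nonlinear stability.\\
\emph{2020 MSC}: 35L72; 35B35; 35C08; 58J45.
\end{abstract}

\section{Introduction and main results}

Faddeev \cite{F} proposed to describe particles by topological solitons of a field $\n:\mathbb R^{1+n}\to\mathbb S^2$. With the metric $\mathrm{diag}(-1,1,\dots,1)$, the action is
\begin{align}\label{action}
-\int\Big(\frac12\partial_\alpha\n\cdot\partial^\alpha\n+\frac\kappa4F_{\alpha\beta}F^{\alpha\beta}\Big)dxdt,\qquad F_{\alpha\beta}=\n\cdot(\partial_\alpha\n\wedge\partial_\beta\n).
\end{align}
Its critical points solve the quasilinear system
\begin{align}\label{EL}
\n\wedge\partial_\alpha\partial^\alpha\n+\kappa(\partial_\alpha F^{\alpha\beta})\partial_\beta\n=0.
\end{align}
We take $n=2$ and $0\le\kappa\le1$. The Faddeev model is $\kappa=1$, and $\kappa=0$ is the wave map equation. Data which are constant near infinity have an integer degree, and the flow preserves it.

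For the static theory we refer to Lin and Yang \cite{LY}. For the evolution, Lei, Lin and Zhou \cite{LLZ} proved global existence for small data in the plane. In the equivariant class, small critical data were treated by Geba, Nakanishi and Zhang \cite{GNZ}, and large data by Creek \cite{C} and Geba and Grillakis \cite{GG}. See also Jeong \cite{J} for the corotational Skyrme model. Without symmetry, Liu, Zha and Zhou \cite{LZZ} proved the global stability of a class of large solutions with values in a geodesic, and Luo, Wang and Wei \cite{LWW} solved the problem with short pulse data in three dimensions. The solutions in these works without symmetry are topologically trivial and disperse. They contain none of the solitons for which the model was designed.

The same gap exists for wave maps. Sterbenz and Tataru \cite{ST} showed that a wave map which fails to scatter develops a harmonic map along a sequence of times; see also \cite{G,DJKM}. Stable soliton dynamics are known in the equivariant class, through the blow-up theorems of Rodnianski and Sterbenz \cite{RS} and Rapha\"el and Rodnianski \cite{RR}. The global non-scattering solutions of Bejenaru, Krieger and Tataru \cite{BKT}, Pillai \cite{P} and Hwang and Kim \cite{HK} are equivariant too, as is the soliton resolution theorem of Jendrej and Lawrie \cite{JL}. The closest result without symmetry that we know is that of Krieger, Miao and Schlag \cite{KMS}, on perturbations of the finite regularity one-bubble blow-up solutions of \cite{KST}. To our knowledge, no open set of non-symmetric global solutions carrying a soliton was known for either equation.

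The purpose of this paper is to produce such open sets, with any number of solitons of either orientation, and to determine their asymptotics. By scaling, the planar Faddeev model has no static soliton of finite energy. The stable objects that we find are Belavin--Polyakov solitons \cite{BP} which move apart and expand slightly more slowly than linearly.

The rest of this section fixes notations and states the results. Section 2 collects the tools, and Sections 3 and 4 prove the two theorems.

\subsection{Notations}

Identify $\mathbb R^2$ with $\mathbb C$ and let
\[
\Pi(w)=\frac{(2\,\mathrm{Re}\,w,\ 2\,\mathrm{Im}\,w,\ 1-|w|^2)}{1+|w|^2},\qquad w\in\mathbb C\cup\{\infty\}.
\]
The vacuum is $\n_\infty=\Pi(0)$. For $\lambda\in\mathbb C\setminus\{0\}$, the \emph{soliton} $\Pi(\lambda/x)$ and the \emph{antisoliton} $\Pi(\lambda/\bar x)$ are harmonic maps of size $|\lambda|$, energy $4\pi$ and degree $\pm1$.

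In the cone $|x|<t$ we use coordinates $(s,z)\in\mathbb R\times\DD$, where $\DD$ is the unit disc:
\begin{align}\label{coord}
t=e^s\gamma(z),\quad x=tV(z),\qquad \gamma(z)=\frac{1+|z|^2}{1-|z|^2},\quad V(z)=\frac{2z}{1+|z|^2}.
\end{align}
Thus $z$ labels the velocity $V(z)$, with Lorentz factor $\gamma(z)$, and $e^{2s}=t^2-|x|^2$. The Minkowski metric becomes $e^{2s}(-ds^2+h)$, where $h=\Omega^2|dz|^2$, $\Omega=2/(1-|z|^2)$, is the hyperbolic metric. We write
\[
\n(t,x)=\phi(s,z)=\Pi(w(s,z)).
\]
The gradient $\nabla$, the norms $\|\cdot\|_p$ and all integrals refer to $(\DD,h)$, unless the Euclidean area $dA$ is displayed. A prime denotes $d/ds$.

A \emph{configuration} $(\iota,a)$ consists of signs $\iota_1,\dots,\iota_N\in\{\pm1\}$ and distinct points $a_1,\dots,a_N\in\DD$, with $N\ge1$. Put $[y]_j=y$ if $\iota_j=1$ and $[y]_j=\bar y$ if $\iota_j=-1$. Define a Hermitian matrix $K=K(a)$ by
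\begin{align}\label{K}
K_{jl}=(1-|a_j|^2)(1-|a_l|^2)\times
\begin{cases}[1-\bar a_ja_l]_j^{-2},&\iota_j=\iota_l,\\ [\bar a_j-\bar a_l]_j^{-2},&\iota_j\ne\iota_l,\end{cases}
\end{align}
and let $\nu(a)$ be its least eigenvalue. We call $(\iota,a)$ \emph{admissible} if $\nu(a)$ is positive and simple and its eigenvector has no zero entry. This is an open condition, and by Lemma \ref{adm} it can be satisfied for every choice of signs.

\subsection{Main results}

Fix an admissible configuration $(\iota,a^0)$. Let $\nu=\nu(a^0)$, and let $\e=(\e_j)$ be a corresponding unit eigenvector. Let $f_1\in C_c^\infty(\DD;\mathbb C)$. Let $f_0$ be any smooth complex function on $\DD\setminus\{a^0_1,\dots,a_N^0\}$ which vanishes near $\partial\DD$ and such that
\[
f_0-\frac{(1-|a_j^0|^2)\e_j}{[z-a_j^0]_j}\quad\text{is smooth near }a_j^0,\qquad 1\le j\le N.
\]
We prescribe on a hyperboloid the data
\begin{align}\label{data}
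s=s_0:\qquad w=e^{-\sqrt{\nu s_0}}f_0,\qquad \partial_sw=e^{-\sqrt{\nu s_0}}f_1 .
\end{align}
These are smooth data for $\phi$, of degree $\sum\iota_j$.

\begin{thm}\label{thm1}
Let $r>0$. For all sufficiently large $s_0$ and all $\kappa\in[0,1]$, problem \eqref{EL}, \eqref{data} has a smooth solution for all $s\ge s_0$. There are $a_j(s)\in\DD$, $c_j(s)\in\mathbb C$ and an admissible configuration $(\iota,a^\infty)$ with $|a^\infty-a^0|\le r$ such that, as $s\to\infty$,
\begin{gather}
a(s)\to a^\infty,\qquad \log|c_j(s)|=-\sqrt{\nu(a^\infty)s}+O(s^{1/4}),\label{as1}\\
\Big\|\phi-\Pi\Big(\sum_j\frac{c_j(s)}{[z-a_j(s)]_j}\Big)\Big\|_\infty+\|\partial_s\phi\|_2\to0,\qquad \frac12\|\nabla\phi\|_2^2\to4\pi N.\label{as2}
\end{gather}
\end{thm}

Let $T=e^{2s_0}$. After extension by $\n_\infty$, this solution is a smooth solution $\bar\n$ of \eqref{EL} on $[T,\infty)\times\mathbb R^2$, constant for $|x|\ge t-2$. Our main result is that $\bar\n$ is globally stable.

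\begin{thm}\label{thm2}
Let $\bar\n$ be as above, with $s_0$ sufficiently large. There is $\varepsilon_0>0$ with the following property. Let $(\n_0,\n_1):\mathbb R^2\to T\mathbb S^2$ be smooth, equal to $(\n_\infty,0)$ for $|x|\ge T-1$, and satisfy
\[
\|\n_0-\bar\n(T)\|_{H^7(\mathbb R^2)}+\|\n_1-\partial_t\bar\n(T)\|_{H^6(\mathbb R^2)}\le\varepsilon_0 .
\]
Then \eqref{EL} has a unique smooth solution on $[T,\infty)\times\mathbb R^2$ with these data at $t=T$. There are an admissible configuration $(\iota,a^\infty)$ with $|a^\infty-a^0|\le r$ and functions $x_j(t),\lambda_j(t)\in\mathbb C$ such that, as $t\to\infty$,
\begin{gather}
\sup_{x\in\mathbb R^2}\Big|\n(t,x)-\Pi\Big(\sum_{j=1}^N\frac{\lambda_j(t)}{[\Lambda_j(x-x_j(t))]_j}\Big)\Big|\to0,\label{as3}\\
\frac{x_j(t)}t\to V(a_j^\infty),\qquad |\lambda_j(t)|=t\exp\Big(-\sqrt{\nu(a^\infty)\log t}+O\big((\log t)^{1/4}\big)\Big).\label{as4}
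\end{gather}
Here $\Lambda_j$ multiplies the component along $V(a_j^\infty)$ by $\gamma(a_j^\infty)$ and fixes the orthogonal component.
\end{thm}

\begin{rem}
For one soliton, every velocity is admissible and $\nu=1$. To leading order in the exponent, the resulting law $te^{-\sqrt{\log t}}$ is the counterpart at $t=\infty$ of the stable corotational blow-up law in \cite{RR}. For a pair with relative Lorentz factor $\gamma_{12}$, we have $\nu=(\gamma_{12}-1)/(\gamma_{12}+1)$ if the signs agree, and $\nu=(\gamma_{12}-3)/(\gamma_{12}-1)$ if they differ. So there are stable soliton--antisoliton pairs as soon as $\gamma_{12}>3$. In particular, non-dispersive solutions fill an open set even in degree zero.
\end{rem}

\begin{rem}
Computing the conserved energy on the hyperboloid $s=s_0$ shows that it tends to $4\pi\sum\gamma(a_j^0)$ as $s_0\to\infty$. By Lemma \ref{adm}(iii), in each degree $d\neq0$ we therefore obtain open sets with energy arbitrarily close to the topological lower bound $4\pi|d|$. We make no claim about non-admissible configurations, the backward evolution, or perturbations without compact support.
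\end{rem}

In the coordinates \eqref{coord}, the system is a damped wave map equation on the hyperbolic plane, with a quasilinear term of size $e^{-2s}$. The solitons become bubbles of size $\mu\approx e^{-\sqrt{\nu s}}$. We use the damping to close an estimate at the $H^2$ level, with no dispersive theory for the linearized operator. Higher derivatives then grow at most like powers of $1/\mu$, which $e^{-2s}$ absorbs.

Several ingredients come from earlier work. The monotonicity of the energy on hyperboloids is used in \cite{ST}, and decay in forward self-similar coordinates is used for supercritical wave maps by Bonk and Donninger \cite{BD}. The use of the Bogomolny factorization in higher order energies goes back to \cite{GKT,RS,RR}. Our modulation equations have parabolic analogues, in the harmonic map flow on a disc \cite{BHK,AH} and in the Green's function matrix of Cort\'azar, del Pino and Musso \cite{CDM}.

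\section{Preliminaries}

Choose $r_0>0$ so that the discs $D_j^k=\{|z-a_j^0|<kr_0\}$ have disjoint closures in $\DD$ when $k=5$. Set
\[
U=\DD\setminus\bigcup_jD_j^1,\qquad U'=\DD\setminus\bigcup_jD_j^2 .
\]
Fix $\zeta_j\in C_c^\infty(D_j^4;[0,1])$ equal to $1$ on $D_j^3$, and put $\varsigma=\sum\iota_j\zeta_j$. We denote by $\partial_j,\db_j$ the Wirtinger derivatives in the coordinate $[z]_j$, and contours in $D_j^5$ are oriented by this coordinate. On these discs hyperbolic and Euclidean norms are comparable. All maps $\phi$ below equal $\n_\infty$ near $\partial\DD$.

\subsection{The equation in self-similar coordinates}

Let $J=\phi\wedge\cdot$, $\omega(X,Y)=\langle JX,Y\rangle$ and $R(X,Y)X'=\langle Y,X'\rangle X-\langle X,X'\rangle Y$. We write $D$, $D_s$ and $\bD$ for the spatial, time and space-time covariant derivatives of $\phi^*T\mathbb S^2$-valued tensors on $(\mathbb R\times\DD,g)$, where $g=-ds^2+h$. Lengths of tensors are measured with $ds^2+h$. Components $\phi_i$ of $\nabla\phi$ refer to an oriented orthonormal frame, so that $R(\phi_1,\phi_2)=-F_{12}J$. Put
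\[
\psi=\partial_s\phi,\qquad\Phi=(\psi,\nabla\phi),\qquad\tau=D_i\phi_i,\qquad\varepsilon=\kappa e^{-2s}.
\]
Up to sign, the action is $\int e^s(\frac12\langle\phi_\alpha,\phi^\alpha\rangle+\varepsilon\mathcal V)\,d\mathrm{vol}_g$. Here $\mathcal V=\frac14F_{\alpha\beta}F^{\alpha\beta}$, with indices raised by $g$, is a quartic polynomial in $\Phi$ with parallel coefficients. Hence \eqref{EL} becomes
\begin{align}\label{quasi}
\cG^{\alpha\beta}D_\alpha\phi_\beta-\psi=\varepsilon\frac{\partial\mathcal V}{\partial\phi_s},\qquad \cG^{\alpha\beta}=g^{\alpha\beta}I+\varepsilon\frac{\partial^2\mathcal V}{\partial\phi_\alpha\partial\phi_\beta}=(\cG^{\beta\alpha})^{T}.
\end{align}
In particular
\begin{align}\label{damped}
D_s\psi+\psi=\tau+\cR,\qquad|\cR|\lesssim\varepsilon|\Phi|^2(|\Phi|+|\bD\Phi|).
\end{align}

We use the following standard facts. While $\varepsilon|\Phi|^2$ is below a small absolute constant, \eqref{quasi} is, in any chart of the target, a second order hyperbolic system with symmetric principal part. By \cite{HKM} and finite speed of propagation, smooth data have a unique local smooth solution. It continues as long as this smallness persists and $\Phi$ is bounded in $H^3$. The same holds on the slices $t=\mathrm{const}$ while $\kappa|\partial\n|^2$ is small, and there the solution depends continuously on the data in $H^7\times H^6$. Finally, \eqref{action} satisfies the dominant energy condition \cite{W}. So a solution whose data are $(\n_\infty,0)$ on a part of a slice is constant in the domain of dependence of that part. In particular, compact support in $\DD$ is preserved.

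\subsection{Bogomolny type identities}

For a $\phi^*T\mathbb S^2$-valued one-form $\Xi$ on $\DD$ define
\[
(M\Xi)_1=\Xi_1+\varsigma J\Xi_2,\qquad(M\Xi)_2=\Xi_2-\varsigma J\Xi_1 .
\]
The operator $M$ is symmetric and commutes with $D_s$, and $M^2=2M$ where $|\varsigma|=1$. Put
\[
\chi=M\nabla\phi,\qquad\xi=D_s\chi=MD\psi,\qquad\cL=-D_iD_i-\varsigma F_{12},\qquad Q(X)=\int\langle\cL X,X\rangle .
\]
In the coordinate $w$, the metric of $\mathbb S^2$ is $\sigma|dw|^2$ with $\sigma=4(1+|w|^2)^{-2}$, and $J$ is multiplication by $i$. On $D_j^3$ the form $\chi$ is represented by $2\db_jw\,d\overline{[z]_j}$, so that $|\chi|\approx\sqrt\sigma|\db_jw|$ there.

\begin{Lemma}\label{bog}
(i) We have $|\mathrm{div}\chi|+|\mathrm{curl}\chi|\lesssim|\tau|+|\nabla\varsigma||\nabla\phi|$ and
\begin{align}\label{weitz}
\|D\chi\|_2^2-2\int F_{12}\,\omega(\chi_1,\chi_2)=\|\mathrm{div}\chi\|_2^2+\|\mathrm{curl}\chi\|_2^2+\|\chi\|_2^2 .
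\end{align}
Where $|\varsigma|=1$, we have $-2F_{12}\,\omega(\chi_1,\chi_2)=(\frac12|\nabla\phi|^2-\frac14|\chi|^2)|\chi|^2$.

(ii) For every compactly supported section $X$,
\begin{align}\label{Qform}
Q(X)=\int\langle MDX,DX\rangle-\int d\varsigma\wedge\omega(X,DX).
\end{align}

(iii) $D_s\tau+\cL\psi=\langle\psi,J\phi_i\rangle J\chi_i$.
\end{Lemma}
\begin{proof}
(i) Since $D_1\phi_2=D_2\phi_1$, the divergence and curl of $\chi$ are $\tau$ and $-\varsigma J\tau$, up to terms containing $\nabla\varsigma$. Identity \eqref{weitz} is the Weitzenb\"ock formula, obtained by integrating $\langle D_i\chi_k,D_k\chi_i\rangle$ by parts twice and using $\mathrm{Ric}=-h$. If $|\varsigma|=1$, then $\chi_2=-\varsigma J\chi_1$. This gives $\omega(\chi_1,\chi_2)=-\frac\varsigma2|\chi|^2$ and $|\chi|^2=2|\nabla\phi|^2-4\varsigma F_{12}$.

(ii) We have $\langle MDX,DX\rangle=|DX|^2-2\varsigma\omega(D_1X,D_2X)$. The exterior derivative of $\omega(X,DX)$ is $2\omega(D_1X,D_2X)-F_{12}|X|^2$ times the area form. Multiply by $\varsigma$ and apply Stokes' theorem.

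(iii) We have $D_s\tau=D_iD_i\psi+\langle\psi,J\phi_i\rangle J\phi_i$ and $\langle\psi,J\phi_2\rangle\phi_1-\langle\psi,J\phi_1\rangle\phi_2=-F_{12}\psi$.
\end{proof}

\subsection{Sobolev and Hardy type inequalities}

By Kato's inequality, the Sobolev and Ladyzhenskaya inequalities of the hyperbolic plane hold for sections, with constants independent of $\phi$.

\begin{Lemma}\label{sob}
For $f\in H_0^1(\DD)$, $2\le q<\infty$ and $p\in\{2,4\}$,
\begin{gather}
\|f\|_q\lesssim_q\|\nabla f\|_2,\qquad\|f\|_\infty\lesssim\|\nabla f\|_2+\|\nabla f\|_4,\label{hardy}\\
\|\nabla f\|_{L^p(D_j^2)}\lesssim\|\db_jf\|_{L^p(D_j^3)}+\|\nabla f\|_{L^2(U)}.\label{CZ}
\end{gather}
For a tensor $X$ and $0<\ell<1/2$,
\begin{align}\label{BG}
\|X\|_\infty\lesssim|\log\ell|^{1/2}(\|X\|_2+\|DX\|_2)+\ell\|DX\|_\infty .
\end{align}
If $\|\nabla\phi\|_{L^2(U)}$ is sufficiently small, then
\begin{align}\label{small}
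\|\nabla\phi\|_{L^4(U')}\lesssim\|\tau\|_2+\|\nabla\phi\|_{L^2(U)}.
\end{align}
\end{Lemma}
\begin{proof}
Hardy's inequality in the disc reads $\|f\|_2\le2\|\nabla f\|_2$. With the Sobolev embedding it gives \eqref{hardy}. For \eqref{CZ}, subtract the mean of $f$ on $D_j^3\setminus D_j^2$, cut off in this annulus, and use the Calder\'on--Zygmund and Sobolev--Poincar\'e inequalities. Estimate \eqref{BG} is the Brezis--Gallou\"et inequality \cite{BG}: compare $|X|$ with its mean on a ball of radius $\ell$.

For \eqref{small}, take a cut-off $\zeta$ supported in $U$ and equal to $1$ on $U'$, and let $E=\|\nabla\phi\|_{L^2(U)}^2$. Bochner's formula and the embedding $W^{1,1}\subset L^2$ give
\[
\|\zeta D\nabla\phi\|_2^2\lesssim\|\tau\|_2^2+E+\int\zeta^2|\nabla\phi|^4,\qquad\int\zeta^2|\nabla\phi|^4\lesssim E\big(\|\zeta D\nabla\phi\|_2^2+E\big).
\]
For small $E$ the claim follows by absorption.
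\end{proof}

\subsection{Functions with a pole}

Let $\mathcal Cf=\frac1{\pi y}*f$ be the Cauchy transform in the $y$-plane. It inverts $\db$, and it maps $L^p$ to $L^q$ if $1<p<2$ and $\frac1q=\frac1p-\frac12$.

\begin{Lemma}\label{cauchy}
Let $B\Subset B'$ be discs, with $B$ centred at $0$, and let $k\in\{1,2\}$. Let $f$ be smooth on $\overline{B'}\setminus\{0\}$, with $y^kf$ and $y^{k+1}\db f$ bounded. Put $\rho=y^{-k}\mathcal C(1_By^k\db f)$. There are constants $p_l$ such that
\[
f^\flat=f-\sum_{l=1}^kp_ly^{-l}-\rho
\]
belongs to $W^{1,4}_{\rm loc}(B')$ and satisfies $\db f^\flat=1_{B'\setminus B}\db f$. Moreover $p_1=\frac1{2\pi i}\oint_{\partial B}f\,dy$.
\end{Lemma}
\begin{proof}
Let $f^*=\mathcal C(1_{B'\setminus B}\db f)\in W^{1,4}_{\rm loc}$. As $y^kf$ is bounded, its distributional $\db$ derivative has no mass at $0$. Hence $y^k(f-\rho-f^*)$ is holomorphic in $B'$, and we let $\sum p_ly^{-l}$ be the principal part of $f-\rho-f^*$. Both $f^*$ and $\rho$ are continuous across $\partial B$. The first is holomorphic inside $B$. The second is holomorphic outside $B$ and is $O(|y|^{-k-1})$ at infinity. So both have zero integral over $\partial B$.
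\end{proof}

\subsection{Admissible configurations}

\begin{Lemma}\label{adm}
(i) If $N=1$, then $K=1$. If $N=2$, then $\nu=1-2/(\gamma_{12}+\iota_1\iota_2)$, where $\gamma_{12}=\cosh\mathrm{dist}_h(a_1,a_2)$, and the configuration is admissible exactly when $\nu>0$.

(ii) For every $N$ and every choice of signs there are admissible configurations.

(iii) If all signs agree and $0<a_1<\dots<a_N<1$, the configuration is admissible.
\end{Lemma}
\begin{proof}
Let $d_{jl}=\mathrm{dist}_h(a_j,a_l)$. Then $|K_{jl}|$ equals $\cosh^{-2}(d_{jl}/2)$ for equal signs and $\sinh^{-2}(d_{jl}/2)$ for opposite signs. This proves (i).

For (ii), take real $a_j$ with $d_{jl}=|j-l|d$. As $d\to\infty$, the matrix $\frac14e^d(K-I)$ tends to the adjacency matrix of a path. The least eigenvalue of the latter is simple, with eigenvector $((-1)^j\sin\frac{\pi j}{N+1})_j$.

In case (iii), $(1-a_ja_l)^{-2}=\sum_k(k+1)a_j^ka_l^k$. By the Cauchy--Binet formula and the positivity of generalized Vandermonde determinants, all minors of $K$ are positive. Thus $K$ is positive definite and $(-1)^{j+l}(K^{-1})_{jl}>0$. Now apply the Perron--Frobenius theorem.
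\end{proof}

\section{Proof of Theorem \ref{thm1}}

The proof is a bootstrap argument. We first define the quantities which enter it.

Suppose that at time $s$ the function $w$ is finite except at $N$ points $a_j\in D_j^1$. Put $y_j=[z-a_j]_j$ and $\varrho=\min_j|y_j|$. Define the regularized residues
\begin{align}\label{cdef}
c_j=\frac1{2\pi i}\oint_{\partial D_j^2}w\,dy_j-\frac1\pi\int_{D_j^2}\frac{\db_jw}{(1+|w|^2)^2}\,dA .
\end{align}
They depend smoothly on $s$, because $(1+|w|^2)^{-2}dw$ is a smooth one-form on $\mathbb S^2$. Let
\[
b_j=\frac{c_j}{1-|a_j|^2},\qquad\mu=|b|,\qquad L=\log\frac1\mu,
\]
and let $b^\perp$ be the part of $b\in\mathbb C^N$ orthogonal to $\mathbb C\e$. We shall compare $w$ with
\[
W=\sum_lc_l\Big[\frac1{z-a_l}-\frac{\bar z}{1-a_l\bar z}\Big]_l .
\]
This function vanishes on $\partial\DD$ and is harmonic off its poles. The derivative $\db_jW$ extends smoothly to $a_j$, and by \eqref{K}
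\begin{align}\label{WK}
\db_jW(a_j)=-\frac{(K(a)b)_j}{1-|a_j|^2}.
\end{align}

Extending the inner product complex bilinearly, we define the momenta and forces
\[
P_j^l=\int\zeta_jy_j^l\langle\psi,\partial_j\phi\rangle\quad(l=0,1),\qquad\mathcal F_j=8\pi b_j\overline{(K(a)b)_j}.
\]
With $\eta=\tau-\psi$ and $Z_i=R(\psi,\phi_i)\psi$, we define
\begin{align*}
\cN&=\|\psi\|_2+\|\xi\|_2+\|D\psi\|_{L^2(U)},\\
H&=\frac12\|\eta\|_2^2+\frac12\|\tau\|_2^2+Q(\psi)-2\int\langle\chi,Z\rangle .
\end{align*}
Finally, let $Y_m=\|\bD^m\Phi\|_2$ and $Y=Y_0+\dots+Y_3$. For $m=1,2$ and $\Psi=\bD^m\Phi$, put
\[
\cE_m=\frac12\int\Big(-\langle\cG^{ss}D_s\Psi,D_s\Psi\rangle+\langle\cG^{ik}D_k\Psi,D_i\Psi\rangle-\langle\cG^{s\beta}D_\beta\Psi,\Psi\rangle+\frac12|\Psi|^2\Big).
\]

Let $\mathfrak g$ be the gap between the two lowest eigenvalues of $K(a^0)$, with $\mathfrak g=1$ if $N=1$. Choose $\theta\in(0,\frac14)$ small, and then $r_1<\min(r,r_0/2)$ small, so that the following holds for $|a-a^0|\le r_1$. The configuration $(\iota,a)$ is admissible, it has a lowest unit eigenvector within distance $\theta$ of $\e$, and $\|K(a)-K(a^0)\|\le\mathfrak g\theta^2/100$. Moreover, if $|b^\perp|\le\theta|b|$, then
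\begin{align}\label{cone}
|b_j|\approx|b|\ \text{ for all }j,\qquad\tfrac34\nu|b|^2\le\langle K(a)b,b\rangle\le\tfrac32\nu|b|^2 .
\end{align}
Let $k_0\in(0,\frac14]$ and $A_1,A_2\ge1$ be constants to be chosen, and put
\[
\delta=\delta(s)=s^{-1/4}+e^{-k_0(s-s_0)} .
\]
We say that a solution is \emph{trapped} at a time $s\ge s_0$ if $w$ has poles as above and
\begin{gather}
|a-a^0|<r_1-s^{-1},\qquad|b^\perp|<\theta\mu,\qquad\sqrt{\nu s/2}<L<\sqrt{2\nu s},\tag{T1}\\
\sup_{0<|y_j|\le\sqrt\mu}\Big|\frac{y_jw}{c_j}-1\Big|<\frac12,\quad\sup_{\varrho\ge\sqrt\mu}|w|<1,\quad\|\psi\|_\infty<1,\quad\|\chi\|_2+\|\nabla\phi\|_{L^2(U)}<L\mu,\tag{T2}\\
\|\tau\|_2+\cN<A_1^2\delta\mu,\qquad Y<\mu^{-20},\tag{T3}\\
|P_j^0|<\mu^{3/2},\qquad|P_j^1-\mathcal F_j|<A_2\delta\mu^2,\tag{T4}\\
H<A_1^2\delta^2\mu^2,\qquad\cE_1<\mu^{-12},\qquad\cE_2<\mu^{-38}.\tag{T5}
\end{gather}
By (T2), each $a_j$ is a nondegenerate zero of $1/w$, so it moves smoothly. Also $1/(y_jw)$ is continuous up to $|y_j|=0$ in polar coordinates. Hence being trapped is an open condition, both in $s$ and under space-time $C^4$ perturbations supported in a fixed compact subset of $\DD$.

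\begin{prop}\label{trap}
There is $k_0$ such that the following holds if $A_1$, then $A_2$, and then $s_0$ are taken sufficiently large. Let a smooth solution be trapped at time $s_1$. Assume that either
\begin{itemize}
\item[(a)] $s_1\ge2s_0$, or
\item[(b)] $s_1=s_0$ and $|e^{\sqrt{\nu s_0}}b(s_0)-\e|\le s_0^{-1}$.
\end{itemize}
Then the solution exists and is trapped for all $s\ge s_1$. It satisfies \eqref{as1} and \eqref{as2} with $|a^\infty-a^0|\le r_1$.
\end{prop}

In Sections 3.1--3.3 we assume (T1)--(T5) with non-strict inequalities. The constants in $C$, $\lesssim$, $O(\cdot)$ are independent of $k_0,A_1,A_2,s_0,\kappa$. Those in $C_1$, $O_1(\cdot)$ may depend on $A_1$, and those in $C_2$, $O_2(\cdot)$ on $A_1$ and $A_2$. We write $X\la X'$ or $X=\tO(X')$ if $|X|\le L^CX'$. We always take $s_0$ large enough for $C_2$ to be smaller than any fixed positive power of $L$ which occurs. Note that
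\begin{align}\label{basic}
L^{-1/2}\lesssim\delta\le2,\qquad\|\Phi\|_\infty+\|\bD\Phi\|_\infty\lesssim\mu^{-20},\qquad\varepsilon(1+Y)^{10}\le\mu^{10}.
\end{align}
The last inequality holds because $L\approx\sqrt s$. By (T2) and \eqref{cone} we also have
\begin{align}\label{sigma}
\sqrt\sigma\approx\frac{\varrho^2}{\varrho^2+\mu^2}.
\end{align}
Set $B_j=\{|y_j|<L\mu\}$. When working near $a_j$ we often drop the index $j$.

\subsection{$L^\infty$ estimates}

We first show that the map is very close to a sum of harmonic maps.

\begin{Lemma}\label{shape}
Let $E_j=\sqrt\sigma\,|\partial_jw+c_jy_j^{-2}|$. Then
\begin{gather}
\|\chi\|_2+\|\nabla\phi\|_{L^2(U)}+\big\||\nabla\phi|\chi\big\|_2+L^{-1/2}\|\chi\|_\infty\le C_1\mu,\label{s1}\\
|w-W|\la\mu\ \text{ for }\varrho\ge\mu,\qquad|y_jw/c_j-1|\la\mu+|y_j|\ \text{ on }D_j^4,\label{s2}\\
\|\nabla(w-W)\|_{L^2(U)}\le C_1\delta\mu,\label{s3}\\
\|E_j\|_{L^2(D_j^4)}\la\mu,\quad\|y_jE_j\|_{L^2(D_j^4)}\le C_1\mu,\quad\|\nabla\phi\|_2\lesssim1,\quad\|\nabla\phi\|_4\la\mu^{-1/2}.\label{s4}
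\end{gather}
\end{Lemma}
\begin{proof}
\emph{Step 1: the form $\chi$.} Let $X=\|\tau\|_2+\|\chi\|_2+\|\nabla\phi\|_{L^2(U)}$, so that $X\la\mu$. We use Lemma \ref{bog}(i). The set $\{|\varsigma|<1\}$ lies in $U'$, where $\int|\nabla\phi|^4\lesssim X^4$ by \eqref{small}. The term $\|\chi\|_4^4\lesssim X^2(X^2+\|D\chi\|_2^2)$ can be absorbed. Using also \eqref{BG} with $\ell=\mu^{21}$, we get
\begin{align}\label{chi}
\|D\chi\|_2+\big\||\nabla\phi|\chi\big\|_2\lesssim X,\qquad\|\chi\|_\infty\lesssim\sqrt LX+\mu\la\mu .
\end{align}

\emph{Step 2: pointwise bounds.} Let $v=w-W$. By \eqref{sigma} and \eqref{chi}, $|\db_jv|\la\mu(1+\mu^2|y_j|^{-2})$ on $D_j^3$. Lemma \ref{cauchy}, with $k=1$, $B=B_j$ and $B'=D_j^5$, gives
\[
v=v^\flat+\sum_j\zeta_j\Big(\frac{p_j}{y_j}+\rho_j\Big),\qquad|\rho_j|\la\frac{\mu^3}{|y_j|}\log\Big(1+\frac{L\mu}{|y_j|}\Big).
\]
Here $v^\flat\in H_0^1(\DD)$, $|\db_jv^\flat|\la\mu$ on $D_j^3$, and $|p_j|\lesssim\mu$ by (T2). The norms of $\nabla v^\flat$ in $L^2(U)$ and $L^4(U')$ are $\tO(\mu)$, by (T2) and \eqref{small}. Thus \eqref{hardy} and \eqref{CZ} yield
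\begin{align}\label{vflat}
\|\nabla v^\flat\|_2+\|\nabla v^\flat\|_4+\|v^\flat\|_2+\|v^\flat\|_\infty\la\mu .
\end{align}
Together with (T2), this implies
\begin{align}\label{wsize}
|w|\la\mu/\varrho,\qquad\|w\|_{L^2(\varrho\ge\mu)}\la\mu .
\end{align}
By Stokes' theorem and \eqref{cdef},
\[
\Big|\frac1{2\pi i}\oint_{\partial B_j}w\,dy_j-c_j\Big|\lesssim\int_{B_j}|\chi|+\int_{D_j^2\setminus B_j}|w|^2|\chi|\la\mu^3 .
\]
The left side is also $\tO(\mu^3)$ with $W$ in place of $w$. So in fact $p_j=\tO(\mu^3)$, and \eqref{s2} follows wherever $\varrho\ge\mu^{41}$.

On $\{|y|\le\mu\}$, the function $1/w$ vanishes at $0$ and has second derivatives $O(\mu^{-40})$, by \eqref{basic}. Hence $1/(yw)$ varies by $O(\mu)$ along each ray in $\{|y|\le\mu^{41}\}$. This completes the proof of \eqref{s2}. As $\rho_j$ is holomorphic in $y_j$ outside $B_j$, we also have
\begin{align}\label{vdiff}
|v-v^\flat|+\varrho|\nabla(v-v^\flat)|\la\mu^3/\varrho\qquad\text{for }\varrho\ge2L\mu .
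\end{align}

\emph{Step 3: the outer region.} Let $\zeta$ vanish for $\varrho\le\sqrt\mu$ and equal $1$ for $\varrho\ge2\sqrt\mu$, with $0\le\zeta\le1$ and $|\nabla\zeta|\lesssim\mu^{-1/2}$. On its support $W$ is harmonic, so $|\Delta_hv|\lesssim|\tau|+|w||\nabla w|^2$. On the same set,
\[
|v|+\|\nabla v\|_{L^4}\la\mu,\qquad|w|+\|\nabla w\|_{L^2}\la\sqrt\mu .
\]
Integrating by parts and using \eqref{hardy} and \eqref{vdiff}, we find
\[
\int\zeta|\nabla v|^2\le\int|v|\big(\zeta|\Delta_hv|+|\nabla\zeta||\nabla v|\big)\lesssim\|\tau\|_2(\|\nabla v^\flat\|_2+\mu^2)+\tO(\mu^{5/2})+\tO(\mu^{9/4}).
\]
By \eqref{vflat}, the integral of $|\nabla v^\flat|^2$ over $\{\varrho\le2\sqrt\mu\}$ is $\tO(\mu^{5/2})$. Therefore
\[
\|\nabla v^\flat\|_2\lesssim\|\tau\|_2+\mu^{1.1}\le C_1\delta\mu .
\]
This proves \eqref{s3}. Since $\db_jW=O(\mu)$ on $D_j^3$ and $\|\chi\|_{L^2(\varrho\le2L\mu)}\la\mu^2$, it also gives $X\le C_1\mu$. Now \eqref{s1} follows from \eqref{chi}.

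\emph{Step 4: the cores.} On $\{\varrho\ge2L\mu\}$, the bounds \eqref{s4} follow from $w=W+v$ and the estimates on $v$. On $\{|y|\le4L\mu\}$, let $f=1/w-y/c$. Then $|f|+|\db f|\la\mu$ by \eqref{s2} and \eqref{chi}. The interior Calder\'on--Zygmund estimate gives $\|\nabla f\|_{L^p(|y|\le2L\mu)}\la\mu^{2/p}$ for $p=2,4$. Since
\[
\partial w+\frac c{y^2}=-w^2\partial f-\frac{w^2}c\Big(1-\frac{c^2}{y^2w^2}\Big),
\]
we have $E_j\la|\nabla f|+1$ there. Finally $|\nabla\phi|\lesssim\mu/(|y|^2+\mu^2)+E_j+|\chi|$, and \eqref{s4} follows.
\end{proof}

\subsection{Modulation estimates}

\begin{Lemma}\label{mod}
We have
\begin{gather}
\|\psi\|_\infty\le C_2L^{-1},\qquad|a'|\le\mu,\qquad Lb'=-\tfrac12K(a)b+O_2(\delta\mu),\label{m1}\\
\cN^2\lesssim Q(\psi)+C\delta^2\mu^2,\qquad|Q(\psi)|\lesssim\cN^2 .\label{m2}
\end{gather}
\end{Lemma}
\begin{proof}
\emph{Step 1: decomposition of the velocity.} The section $\psi$ is represented by $u=\partial_sw$, and $D\psi$ by $\nabla u-2\bar wu\nabla w/(1+|w|^2)$. Hence $\xi$ differs from the form represented by $M\nabla u$ by $O(|w||\psi||\chi|)$. By \eqref{chi} and \eqref{wsize}, this difference is $\tO(\mu^2/\varrho)$ pointwise, and $\tO(\mu^2)$ in $L^2$ outside $\bigcup B_j$. Likewise, $D\psi$ and $\nabla u$ differ by $\tO(\mu^2)$ in $L^2(U)$.

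Lemma \ref{cauchy} with $k=2$ gives
\begin{align}\label{udec}
u=u^\flat+\sum_j\zeta_j\Big(\frac{c_j\alpha_j}{y_j^2}+\frac{\beta_j}{y_j}+\tilde\rho_j\Big),\qquad\db_ju^\flat=1_{D_j^3\setminus B_j}\db_ju\ \text{ on }D_j^3 .
\end{align}
Put $S=\sum(|\alpha_j|+|\beta_j|)$, $q=100$ and $\frac1p=\frac12+\frac1q$. By H\"older's inequality,
\[
\|\sqrt\sigma\,\db_ju\|_{L^p(B_j)}\la\mu^{2/q}\|\xi\|_2+\mu^2\la\mu^{1.02}.
\]
By \eqref{sigma}, $|y_j|^2\la\mu^2\sqrt\sigma$ on $B_j$, and $\sqrt\sigma|y_j|^{-2}\lesssim\mu^{-2}$ everywhere. The mapping property of $\mathcal C$ therefore gives $\|\sqrt\sigma\zeta_j\tilde\rho_j\|_q\le\mu^{1.01}$. On $U$, the function $\zeta_j\tilde\rho_j$ is $O(\mu^3)$ in $C^1$. Let $u^*=u^\flat+\sum\zeta_j\tilde\rho_j$. By \eqref{hardy} and \eqref{CZ},
\begin{align}\label{ustar}
\|\nabla u^\flat\|_2+\|\sqrt\sigma u^*\|_q\lesssim\cN+S+\mu^{1.01}\lesssim C_1\delta\mu+S .
\end{align}

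\emph{Step 2: the momenta.} We have $\langle\psi,\partial\phi\rangle=\frac\sigma2(\bar u\,\partial w+u\,\overline{\db w})$. By \eqref{s1}, \eqref{s4} and (T3), $P_j^l$ equals
\begin{align}\label{Pmain}
-\frac c2\int\zeta_jy^{l-2}\sigma\bar u\,\Omega^2dA
\end{align}
up to an error $\tO(\mu^2)$ if $l=0$ and $O_1(\delta\mu^2)$ if $l=1$. We insert \eqref{udec}. Let $\Omega_j=\Omega(a_j)$ and $m=|c|/(|y|^2+|c|^2)$. By \eqref{s2}, on $D_j^4$,
\[
\sigma|c|^2|y|^{-4}=4m^2(1+\tO(\mu)),\qquad\zeta_j^2\Omega^2=\Omega_j^2+O(|y|).
\]
With all integrals and norms taken over $D_j^4$, we have
\begin{gather*}
\int m^2dA=\pi+O(\mu^2),\qquad\int|y|m^2dA\lesssim\mu,\qquad\int|y|^2m^2dA=|c|^2(2\pi L+O(1)),\\
\|m\|_{L^{q/(q-1)}}\lesssim\mu^{0.98},\qquad\|ym\|_{L^{q/(q-1)}}\lesssim\mu .
\end{gather*}
When $l=0$, the leading part of the $\beta_j$ term in \eqref{Pmain} is odd in $y$, and what remains of this term is $\tO(\mu|\beta_j|)$. The terms containing $u^*$ are estimated by \eqref{ustar}. We obtain
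\begin{align*}
P_j^0&=-2\pi\Omega_j^2\bar\alpha_j+O\big(\mu^{0.9}(\mu+S)\big),\\
P_j^1&=-4\pi\Omega_j^2Lc_j\bar\beta_j+O(\mu S)+O_1(\delta\mu^2).
\end{align*}
By (T4), $|\alpha_j|\lesssim\mu^{3/2}+\mu^{0.9}S$ and $L|\beta_j|\lesssim\mu+C_2\delta\mu+S$. Absorbing $S$ and using (T4) again, we get
\begin{align}\label{Sbound}
S\lesssim\frac\mu L(1+C_2\delta),\qquad\frac{L\beta_j}{1-|a_j|^2}=-\frac12(Kb)_j+O_2(\delta\mu).
\end{align}

\emph{Step 3: proof of \eqref{m1}.} By \eqref{udec}, $|\psi|\le CS/\mu+\sqrt\sigma|u^*|$. Average this over a hyperbolic ball of radius $\mu^{21}$ and use $|D\psi|\lesssim\mu^{-20}$. This gives
\[
\|\psi\|_\infty\lesssim S/\mu+C_2\mu^{1-42/q}+\mu\le C_2/L .
\]
Differentiating $(1/w)(s,a_j(s))=0$ and using (T2), we get $|a'|\lesssim\mu\|\psi\|_\infty$.

Next, Lemma \ref{cauchy} and Stokes' theorem give
\[
\beta_j=\frac1{2\pi i}\oint_{\partial D_j^2}u\,dy-\frac1\pi\int_{D_j^2\setminus B_j}\db u\,dA .
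\]
We compare this with the derivative of \eqref{cdef}. The area integrand in \eqref{cdef} is a smooth one-form on $\mathbb S^2$ applied to a component of $\chi$. So its $s$-derivative is $O(|\xi|+|\psi||\chi|)$, which contributes $\tO(\mu^2)$ on $B_j$. Outside $B_j$, this derivative is $\db u+O(|w|^2|\db u|+|w||\psi||\chi|)$, and by \eqref{wsize} the error has integral $\tO(\mu^2)$. Thus $c_j'=\beta_j+\tO(\mu^2)$, and \eqref{m1} follows from \eqref{Sbound}.

\emph{Step 4: proof of \eqref{m2}.} The bound $|Q(\psi)|\lesssim\cN^2$ is clear from \eqref{Qform}. Let $Q_0$ be the right side of \eqref{Qform} for complex functions, with the flat connection, the metric $4|dw|^2$ and $J=i$. The proof of \eqref{Qform}, now with zero curvature, shows that $Q_0(u^\flat)=4\|\nabla u^\flat\|_2^2$.

We compare $Q(\psi)$ with $Q_0(u^\flat)$. On $B_j$ we have $M\nabla u^\flat=0$, and on $D_j^3\setminus B_j$ we have $M\nabla u^\flat=M\nabla u$. On $U$, the difference $u-u^\flat$ is $O(S+\mu^3)$ in $C^1$ and is supported in $\bigcup D_j^4$. Outside $\bigcup B_j$, $\sigma=4+O(L^{-2})$ by (T2) and \eqref{wsize}. With Step 1 and \eqref{Sbound}, it follows that
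\[
Q(\psi)=\frac12\sum_j\|\xi\|_{L^2(B_j)}^2+4\|\nabla u^\flat\|_2^2+O_2(\delta\mu^2/L).
\]
The same comparisons, together with \eqref{udec} and \eqref{hardy}, give
\[
\cN\lesssim\sum_j\|\xi\|_{L^2(B_j)}+\|\nabla u^\flat\|_2+\sqrt L\,S+\mu^{1.01}.
\]
By \eqref{basic} and \eqref{Sbound}, $\sqrt L\,S\lesssim\delta\mu$ and $C_2/L\le\delta$. This proves \eqref{m2}, with constants independent of $A_1$ and $A_2$.
\end{proof}

\begin{Lemma}\label{mom}
We have $(P_j^0)'+P_j^0=O_1(\mu^2)$ and $(P_j^1-\mathcal F_j)'+(P_j^1-\mathcal F_j)=O_1(\delta\mu^2)$.
\end{Lemma}
\begin{proof}
Equation \eqref{damped} implies the local momentum law
\[
(\partial_s+1)\langle\psi,\partial\phi\rangle=2\Omega^{-2}\db\big(\sigma\,\partial w\,\overline{\db w}\big)+\tfrac12\partial|\psi|^2+\langle\cR,\partial\phi\rangle .
\]
Multiply by $\zeta_jy^l$ and integrate by parts. The last two terms contribute $O(\|\psi\|_2^2+\mu^{10})$. The motion of $a_j$ contributes $O(|a'||P_j^0|)$. Therefore
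\[
(P_j^l)'+P_j^l=-2\int y^l\,\db\zeta_j\ \sigma\,\partial w\,\overline{\db w}\,dA+O_1(\delta\mu^2).
\]
The support of $\db\zeta_j$ lies in $U$. By \eqref{s2} and \eqref{s3}, we may replace $\sigma$ by $4$ and $w$ by $W$ within the same error. The function $y^l\partial W\,\overline{\db W}$ is meromorphic in $y$ on $D_j^4$, so the main term becomes $8\pi$ times its residue at $0$. For $l=0$ this is $O(\mu^2)$. For $l=1$ it is $-8\pi c_j\overline{\db_jW(a_j)}=\mathcal F_j$, by \eqref{WK}. Finally, $|\mathcal F_j'|\le C_2\mu^2/L\le\delta\mu^2$ by \eqref{m1}.
\end{proof}

\subsection{Energy estimates}

\begin{Lemma}\label{low}
There is $k_1\in(0,1]$, independent of $k_0,A_1,A_2,s_0,\kappa$, such that
\[
\|\tau\|_2^2+\cN^2\lesssim H+C\delta^2\mu^2,\qquad H'\le-k_1H+C\delta^2\mu^2 .
\]
\end{Lemma}
\begin{proof}
By \eqref{s1} and \eqref{m1},
\[
\Big|\int\langle\chi,Z\rangle\Big|\lesssim\|\psi\|_\infty\big\||\nabla\phi|\chi\big\|_2\|\psi\|_2\le C_2\delta\mu^2/L\le\delta^2\mu^2 .
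\]
Thus \eqref{m2} gives the first claim, as well as $H\lesssim\|\tau\|_2^2+\cN^2+\delta^2\mu^2$.

We have $D_sD\psi=DD_s\psi+Z$ and $D_s\psi=\eta+\cR$. Differentiating \eqref{Qform}, we get
\[
Q(\psi)'=2\int\langle\cL\psi,\eta+\cR\rangle+2\int\langle\xi,Z\rangle-\int d\varsigma\wedge\omega(\psi,Z).
\]
The second term is too large to be estimated. Since $\xi=D_s\chi$, it is cancelled by the derivative of the last term of $H$. Using $\tau-\eta=\psi$, we find
\begin{align*}
H'+Q(\psi)+\|\eta\|_2^2={}&\int\langle\eta+\tau,D_s\tau+\cL\psi\rangle-2\int\langle\chi,D_sZ\rangle\\
&-\int d\varsigma\wedge\omega(\psi,Z)+\int\langle2\cL\psi-\eta,\cR\rangle .
\end{align*}
Here $|D_sZ|\lesssim|\psi||\nabla\phi||D_s\psi|+|\psi|^2|D\psi|$. Also $\|D\psi\|_2^2=Q(\psi)+\int\varsigma F_{12}|\psi|^2\le C_2L^{-2}$. By Lemma \ref{bog}(iii) and \eqref{basic}, the right side is bounded by a constant times
\begin{align*}
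&\|\psi\|_\infty\big\||\nabla\phi|\chi\big\|_2(\|\eta\|_2+\|\tau\|_2)+\|\chi\|_\infty\|\psi\|_\infty\|\psi\|_2\|D\psi\|_2\\
&\qquad+\|\psi\|_\infty^2\|\psi\|_2\|\nabla\phi\|_{L^2(U)}+\mu^{10}\ \le\ C_2\delta\mu^2/L\ \le\ \delta^2\mu^2 .
\end{align*}
By \eqref{m2}, $Q(\psi)+\|\eta\|_2^2\ge C^{-1}(\|\tau\|_2^2+\cN^2)-C\delta^2\mu^2$. The second claim follows.
\end{proof}

\begin{Lemma}\label{high}
We have $Y\lesssim\mu^{-19}$, and
\[
\cE_1'\le-C^{-1}\cE_1+\mu^{-11},\qquad\cE_2'\le-C^{-1}\cE_2+\mu^{-37}.
\]
\end{Lemma}
\begin{proof}
By \eqref{basic}, $\cE_m\approx Y_m^2+Y_{m+1}^2$. Since $Y_0\lesssim1$, (T5) gives $Y\lesssim\mu^{-19}$. Bochner's formula gives $\|D\nabla\phi\|_2^2\lesssim\|\tau\|_2^2+\|\nabla\phi\|_2^2+\|\nabla\phi\|_4^4$. We have seen that $\|D\psi\|_2+\|D_s\psi\|_2\lesssim1$. Hence \eqref{s4} yields
\begin{align}\label{Y1}
Y_0+Y_1\la\mu^{-1}.
\end{align}

Let $m\in\{1,2\}$ and $\Psi=\bD^m\Phi$. Apply $\bD^{m+1}$ to \eqref{quasi} and commute derivatives, using $D_\alpha\phi_\beta=D_\beta\phi_\alpha$. The curvature tensors of the domain and of the target are parallel. So each commutation replaces two derivatives by a bounded coefficient or by two factors of $\Phi$. We get
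\[
\cG^{\alpha\beta}D_\alpha D_\beta\Psi-D_s\Psi=O(I_m)+I_m^*,\qquad I_m=|\Psi|+\sum_{n_1+n_2+n_3\le m}|\bD^{n_1}\Phi||\bD^{n_2}\Phi||\bD^{n_3}\Phi| ,
\]
where $I_m^*$ collects the terms with a factor $\varepsilon$. These are cubic or quintic in $\Phi$, with at most four derivatives in total and at most three on any factor. Thus $\|I_m^*\|_2\lesssim\varepsilon(1+Y)^5$.

Pair the equation with $-D_s\Psi-\frac12\Psi$ and integrate by parts, using the symmetry of $\cG$. The commutator $[D_s,D_i]\Psi$ is $O(I_m)$. The terms containing $\varepsilon$ which are not part of $\cE_m'$ are $O(\varepsilon(1+Y)^6)$. Hence
\[
\cE_m'+\tfrac12Y_{m+1}^2\lesssim\cE_m^{1/2}\|I_m\|_2+1 .
\]
For $m=1$, Ladyzhenskaya's inequality and \eqref{Y1} give
\[
\|I_1\|_2\lesssim Y_1+\|\Phi\|_6^3+\|\Phi\|_8^2\|\bD\Phi\|_4\la\mu^{-3}+\mu^{-5/2}\cE_1^{1/4}.
\]
By Young's inequality, $\cE_1'\le-C^{-1}\cE_1+\tO(\mu^{-10})$. For $m=2$, (T5) gives $Y_2\lesssim\mu^{-6}$, and so $\|I_2\|_2\lesssim(1+Y_1+Y_2)^3\lesssim\mu^{-18}$. Therefore $\cE_2'\le-C^{-1}\cE_2+C\mu^{-36}$.
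\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition \ref{trap}]
Take $k_0=k_1/4$. By \eqref{basic} and (T3), a solution can be continued as long as it is trapped. Suppose that $s_*>s_1$ is the first time at which it is not trapped. Then (T1)--(T5) hold non-strictly on $[s_1,s_*]$. We show that all of them are strict at $s_*$.

For (T2), this follows from \eqref{s1}, \eqref{s2} and \eqref{m1}. Lemmas \ref{low} and \ref{high} give $\|\tau\|_2+\cN\lesssim A_1\delta\mu$ and $Y\lesssim\mu^{-19}$. This improves (T3) if $A_1$ is large.

We have $|\mu'/\mu|\le C_2/L$ and $\delta'/\delta\ge-k_0$. Suppose that $H=A_1^2\delta^2\mu^2$ at $s_*$. For large $A_1$, Lemma \ref{low} gives $H'\le-3k_0H$ there. Then $H/(\delta^2\mu^2)$ has negative derivative at $s_*$, which is impossible because it was smaller before. The same argument excludes equality in the other two conditions of (T5), by Lemma \ref{high}. It also excludes equality in (T4), by Lemma \ref{mom}, once $A_2$ is large in terms of $A_1$.

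In (T1), equality in the first condition is excluded by $|a'|\le\mu<s^{-2}$. For the other two conditions, suppose first that $s_*\le s_0+s_0^{1/4}$. Then we are in case (b). By \eqref{m1}, the relative change of $b$ on $[s_0,s_*]$ is $O_2(s_0^{-1/4})$, so both conditions are strict. Otherwise $\delta(s_*)$ is as small as we wish. Put $\Theta=|b^\perp|^2/|b|^2$. By \eqref{m1} and the choice of $r_1$,
\begin{align}\label{ode}
(L^2)'=\frac{\langle K(a)b,b\rangle}{|b|^2}+O_2(\delta),\qquad L\Theta'\le-\mathfrak g\Theta(1-\Theta)+\frac{\mathfrak g\theta^2}{50}+C_2\delta .
\end{align}
By \eqref{cone}, $\nu/2<(L^2)'<2\nu$ at $s_*$. Also $\Theta'<0$ at $s_*$ if $\Theta=\theta^2$. So equality is again impossible, and the solution is trapped for all $s\ge s_1$.

We turn to the asymptotics, where constants may depend on the solution. Since $|a'|\le e^{-\sqrt{\nu s/2}}$, $a(s)$ converges faster than any power of $s$ to some $a^\infty$ with $|a^\infty-a^0|\le r_1$. Define $\Theta_\infty$ like $\Theta$, using the lowest eigenvector of $K(a^\infty)$. Then $\Theta_\infty\le4\theta^2\le\frac14$. The computation leading to \eqref{ode} gives
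\[
L\Theta_\infty'\le-C^{-1}\Theta_\infty+Cs^{-1/4}.
\]
As $L\approx\sqrt s$, a large multiple of $s^{-1/4}$ is a supersolution for large $s$. So $\Theta_\infty=O(s^{-1/4})$, and $(L^2)'=\nu(a^\infty)+O(s^{-1/4})$. Integrating, and using $|c_j|\approx\mu$, we get \eqref{as1}.

Finally, \eqref{as2} follows from (T3) and Lemma \ref{shape}. Indeed, up to $o(1)$, the energy in $D_j^1$ is $\int4m^2dA\to4\pi$, and the energy in $U$ tends to zero.
\end{proof}

It remains to check that the data \eqref{data} are trapped and satisfy (b). The constants may now depend on $f_0$ and $f_1$. Let $\mu_0=e^{-\sqrt{\nu s_0}}$. The poles are the points $a_j^0$, and $|\db_jw|\lesssim\mu_0$ on $D_j^5$. Stokes' theorem in \eqref{cdef} gives $b=\mu_0\e+O(\mu_0^3|\log\mu_0|)$. This proves (b) and (T1). The tension $\tau$ is represented by
\[
4\Omega^{-2}\Big(\partial\db w-\frac{2\bar w\,\partial w\,\db w}{1+|w|^2}\Big).
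\]
From this and the expression for $D\psi$ we read off
\[
|\chi|+|\psi|\lesssim\mu,\qquad|\nabla\phi|\lesssim\frac\mu{\varrho^2+\mu^2},\qquad|\tau|+|D\psi|\lesssim\mu(1+|\nabla\phi|).
\]
All these quantities are supported in a fixed compact set. Hence (T2) holds, and
\[
\|\tau\|_2+\cN\lesssim\mu,\qquad|H|+|P_j^1|+|\mathcal F_j|\lesssim\mu^2,\qquad|P_j^0|\lesssim L\mu^2 .
\]
Each spatial derivative of the data costs at most a factor $C/\mu$. Solving \eqref{quasi} for $D_s\psi$ shows that the same is true of time derivatives, so $|\bD^m\Phi|\lesssim\mu^{-m-1}$. Since $\delta(s_0)\ge1$, (T3)--(T5) hold for large $A_1,A_2,s_0$. Theorem \ref{thm1} now follows from Proposition \ref{trap}. \qed

\section{Proof of Theorem \ref{thm2}}

We transfer the perturbed data to a later hyperboloid, apply Proposition \ref{trap} there, and return to Cartesian coordinates.

\subsection{Global existence}

Let the data \eqref{data} be supported in the hyperbolic ball of radius $R_0$ about $0$. By finite speed of propagation, the solution of Theorem \ref{thm1} equals $\n_\infty$ where $t-|x|\le e^{s_0-R_0}$. We may assume that $e^{s_0-R_0}\ge2$. Every point with $t\ge T=e^{2s_0}$ and $t-|x|\ge1$ has $s\ge s_0$. Thus $\bar\n$ is indeed a smooth solution on $[T,\infty)\times\mathbb R^2$.

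For $T\le t\le2T^2$ we have $s\le5s_0$. By \eqref{basic}, on the support of $\partial\bar\n$,
\[
|\partial\bar\n|\lesssim\frac{|\Phi|}{t-|x|}\lesssim e^{-s_0+C\sqrt{s_0}} .
\]
So the local theory on flat slices applies on this interval. If $\varepsilon_0$ is small, the solution $\n$ with data $(\n_0,\n_1)$ exists and is smooth on $[T,2T^2]\times\mathbb R^2$, and it equals $\n_\infty$ for $t-|x|\le1$. It is as close to $\bar\n$ as we wish in $C^4$ of space-time, by the Sobolev embedding and the equation.

Let $s_1=2s_0=\log T$. The part of the hyperboloid $s=s_1$ where $t-|x|\ge1$ is compact and lies in $T\le t\le T^2$. The solution $\bar\n$ is trapped at $s_1$, and this is an open condition. Hence $\n$ is trapped at $s_1$. By case (a) of Proposition \ref{trap}, its data on this hyperboloid generate a smooth solution for all $s\ge s_1$, which remains trapped and equals $\n_\infty$ for $t-|x|\le1$.

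The two solutions agree on their common domain. Indeed, their difference vanishes to first order on the hyperboloid. It solves a linear homogeneous system with the principal part of the first solution, so the energy estimate on flat slices shows that it is zero. Every point with $t\ge T^2$ and $t-|x|\ge1$ has $s\ge s_1$. We have therefore obtained a smooth solution on $[T,\infty)\times\mathbb R^2$. It is unique, by local uniqueness first on flat slices and then on hyperboloids.

\subsection{Conclusion of the proof}

By Proposition \ref{trap}, the solution satisfies \eqref{as1} and \eqref{as2}. The function $s\mapsto e^s\gamma(a_j(s))$ is increasing. Let $s_j(t)=\log t+O(1)$ be its inverse, and define
\[
x_j(t)=tV(a_j(s_j(t))),\qquad\lambda_j(t)=\frac{2t\,b_j(s_j(t))}{\gamma(a_j^\infty)} .
\]
Then \eqref{as4} follows from \eqref{as1}.

Where $t-|x|\le1$, both maps in \eqref{as3} are $\n_\infty+o(1)$. Where $t-|x|\ge1$, we have $s\ge\frac12\log t$, so \eqref{as2} applies uniformly. It remains to compare the two sums term by term.

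Suppose that $z\in D_j^2$. By \eqref{coord}, $|s-s_j|\lesssim|z-a_j(s_j)|$. Hence \eqref{m1} gives
\[
c_j(s)=(1+o(1))c_j(s_j),\qquad z-a_j(s)=(1+o(1))(z-a_j(s_j)),
\]
where $o(1)$ denotes complex numbers which tend to zero uniformly as $t\to\infty$. The inverse of the differential of $V$ at $a_j^\infty$ is $\frac12(1-|a_j^\infty|^2)\gamma(a_j^\infty)\Lambda_j$. Therefore, if $|z-a_j(s_j)|\le\mu(s_j)^{1/2}$,
\[
\frac{c_j(s)}{[z-a_j(s)]_j}=(1+o(1))\frac{\lambda_j(t)}{[\Lambda_j(x-x_j(t))]_j}.
\]
At all other points, both fractions are $o(1)$. Since $\Pi((1+o(1))w+o(1))-\Pi(w)=o(1)$ uniformly in $w$, we obtain \eqref{as3}. This completes the proof of Theorem \ref{thm2}. \qed

\end{document}
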